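\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem*{Lemma*}{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}

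\begin{abstract}
Let $X$ be a curve of genus $g>1$ over a number field $K$. Under a rank condition which is weaker than that of quadratic Chabauty, we bound the heights of the rational points of $X$ effectively, apart from a small and explicit number of classes of points. The bound does not depend on $K$. For Jacobians of $\mathrm{GL}_2$-type the condition holds whenever the rank is less than $g^2$. If the rank is at most $g$, the points exceeding the bound lie in a single orbit of the automorphism group.
\end{abstract}

\title[Real heights and rational points]{Real heights and rational points\\ beyond the quadratic Chabauty range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14G05, 11G50; Secondary 11G30}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $K$ be a number field and $X/K$ a smooth projective curve of genus $g>1$, with Jacobian $J$ of Mordell--Weil rank $r$. The set $X(K)$ is finite \cite{faltings}, but no algorithm is known to determine it in general.

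The method of Chabauty and Coleman \cite{chabauty,coleman} encloses $X(K)$ in a finite set of $p$-adic points when $r<g$. Working within Kim's programme \cite{kim}, Balakrishnan and Dogra \cite{BD1} obtained the same conclusion for $K$ rational or imaginary quadratic, assuming
\begin{equation}\label{eq:qc}
r<g+\rho(J)-1,
\end{equation}
where $\rho(J)$ is the Picard number of $J$ over $K$. Zehavi \cite{zehavi} has recently shown that, over $\Q$, Kim's sets are finite in large depth with no assumption on the rank. None of these results bounds the height of a rational point. Any $p$-adic point which survives the computation might be a rational point too large to have been found, and it is not known that sieving will eliminate it.

In this paper we use N\'eron--Tate heights in place of $p$-adic heights to limit how many such points there can be. The model for our results is the following classical theorem.

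\begin{Theorem}[Dem'janenko \cite{demjanenko}, Manin \cite{manin}]\label{thm:MD}
If $\rk A(K)<\rk\operatorname{Hom}_K(J,A)$ for some $K$-simple abelian variety $A$, then the height on $X(K)$ is effectively bounded.
\end{Theorem}

Its hypothesis fails for the typical curves treated by quadratic Chabauty. To describe what remains true for them, write $J\sim B_1\times\cdots\times B_l$, where the $B_j$ are the isotypic factors over $K$, and put
\[
g_j=\dim B_j,\qquad e_j=\rk\End_K(B_j),\qquad r_j=\rk B_j(K).
\]
The relevant invariant is
\[
\sigma(X/K)=\sum_{j=1}^l\frac{g_je_j}{r_j},
\]
which we take to be $\infty$ if some $r_j$ vanishes. If $\End_K(J)=\Z$, the inequality $\sigma>1$ is Chabauty's condition $r<g$. In the presence of endomorphisms it is considerably weaker.

\begin{Lemma*}[Lemma \ref{lem:sigma}]
Condition \eqref{eq:qc} implies $\sigma(X/K)>1$. If $J$ is isogenous to a product of abelian varieties of $\mathrm{GL}_2$-type, then $\sigma(X/K)\geq g^2/r$.
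\end{Lemma*}

Here $A/K$ is of $\mathrm{GL}_2$-type if $\End_K(A)\otimes\Q$ contains a field of degree $\dim A$.

Let $h$ be the N\'eron--Tate height on $X(\Qb)$, normalised as in Section \ref{sec:corr}. For a curve $Z\subset X\times X$ which is finite over both factors, let $Z(x)$ be the finite set of $y$ with $(x,y)\in Z$. We call an object \emph{effective} if an algorithm computes it from equations for $X$ over $\Qb$ and the stated parameters.

\begin{Theorem}\label{thm:main}
Let $X/\Qb$ be a smooth projective curve of genus $g>1$, and let $s>1$ be rational. There are an effective constant $c$ and an effective curve $Z\subset X\times X$, finite over both factors, with the following properties for every number field $K$ and every model of $X$ over $K$ satisfying $\sigma(X/K)\geq s$.
\begin{enumerate}
\item[(i)] There are points $x_1,\dots,x_n\in X(K)$, with $0\leq n\leq (g-1)/(s-1)$, such that
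\[
X(K)\subset\{x:h(x)\leq c\}\cup Z(x_1)\cup\dots\cup Z(x_n).
\]
\item[(ii)] If $s>(g+1)/2$, the points of $X(K)$ of height greater than $c$ lie in at most $(g-1)/(2s-g-1)$ orbits of $\Aut(X_{\Qb})$.
\end{enumerate}
\end{Theorem}

For $s>g$ there are no exceptional points, and we are in the situation of Theorem \ref{thm:MD}. The borderline value $s=g$ covers the case of real multiplication and rank equal to the genus, which is the main setting of explicit quadratic Chabauty.

\begin{Corollary}\label{cor:gl2}
Suppose that $J$ is isogenous to a product of abelian varieties of $\mathrm{GL}_2$-type and that $r\leq g$. Outside at most one orbit of $\Aut(X_{\Qb})$, the height on $X(K)$ is bounded by an effective constant depending only on $X_{\Qb}$.
\end{Corollary}

Only upper bounds for the $r_j$ are needed. We do not use generators of $J(K)$, a rational base point, or any hypothesis on the $p$-adic closure of $J(K)$. Since $c$ is the same for all twists, we also obtain statements about all rational points rather than the large ones. For the bielliptic curves of \cite{BD1} the result is as follows.

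\begin{Theorem}\label{thm:biell}
Let $f=x^6+a_4x^4+a_2x^2+a_0\in K[x]$ be separable, and let $E_1,E_2$ be the quotients of $X:y^2=f(x)$ by $(x,y)\mapsto(-x,\pm y)$. For $d\in K^\times/K^{\times2}$ let $X^d$ and $E_i^d$ denote the quadratic twists. There is an effective finite set of classes $d$ outside which the following holds. If either
\begin{enumerate}
\item[(i)] $E_1^d(K)$ and $E_2^d(K)$ have rank at most $1$, or
\item[(ii)] $E_1$ and $E_2$ are $K$-isogenous and $E_1^d(K)$ has rank at most $2$,
\end{enumerate}
then the non-Weierstrass points of $X^d(K)$ lie in at most one orbit of $\Aut(X_{\Qb})$.
\end{Theorem}

On such a twist, one known non-Weierstrass point therefore determines all rational points. Case (ii) includes curves with $r=4$ and $\rho(J)=3$, for which \eqref{eq:qc} fails.

\begin{Remark}
Theorem \ref{thm:main} falls short of an effective Mordell theorem. When $\sigma\leq g$ we have no bound for the heights of the $x_i$, and we cannot decide whether they exist. We obtain an effective determination of $X(K)$ only when the permitted number of exceptional classes is exhausted by known points.
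\end{Remark}

Effective results without exceptions are known for special curves, for instance for curves in powers of an elliptic curve of small rank \cite{CVV} and for certain curves mapping to Hilbert modular varieties \cite{alpoge}. For general curves, the method of Vojta and Bombieri \cite{vojta91,bombieri} bounds the number of points above an effective height by a quantity exponential in $r$, and \cite{DGH} gives a uniform bound of that shape for $\#X(K)$. A proof of the Bombieri--Lang conjecture has been announced by OpenAI (see the report in \cite{localheights}). The statement of that conjecture supplies no computable height bound, and we do not use it. The closest precedent for Theorem \ref{thm:biell} is the work of Stoll \cite{stoll}, following Silverman \cite{silverman}, on twists of rank $r<g$. In that range Stoll's bounds are sharper than ours.

We now describe the proof. Quadratic Chabauty uses correspondences on $X$ to constrain the height of a single point. We apply all correspondences simultaneously to a \emph{pair} of points $x,y$, by recording their height pairings in one element $\beta(x,y)\in\End(J)\otimes\R$. In Section \ref{sec:corr} we show that $\beta(x,x)$ tends to the identity, which has norm $\sqrt g$. In Section \ref{sec:orth} we show that $\beta(x,y)$ has norm at most about $1$ for large points not related by $Z$. For the component along the identity, inequalities of this kind are due to Mumford \cite{mumford} and Vojta \cite{vojta91}. The idea of making such inequalities uniform over real endomorphisms is due to R\'emond and Viada \cite{RV}, and our Diophantine input is a theorem of R\'emond \cite{remond}. What we need in addition is the optimal constant. In Section \ref{sec:rank}, a trace argument converts these two estimates into the rank condition. Section \ref{sec:twists} treats twists and examples.

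\section{Correspondences and N\'eron--Tate heights}\label{sec:corr}

In this section and the next we work over $\Qb$. We use the standard effective forms of the height machine \cite{BG}, and the fact that $\End(J)$ can be computed \cite{lombardo}.

\subsection{Notation}
Choose a divisor class $\xi$ such that $(2g-2)\xi$ is the canonical class, and let $\iota:X\to J$ be the map $x\mapsto[x]-\xi$. The image of $\iota(x)$ in $J(\Qb)\otimes\Q$ is independent of $\xi$. It lies in $J(K)\otimes\Q$ if $x$ is a $K$-point of a model of $X$ over $K$.

Let $\Theta$ be a symmetric line bundle defining the principal polarisation, and put
\[
\langle P,Q\rangle=\hat h_\Theta(P+Q)-\hat h_\Theta(P)-\hat h_\Theta(Q),
\qquad
h(x)=\frac{\langle\iota x,\iota x\rangle}{2g}.
\]
Since $\deg\iota^*\Theta=g$, the function $h$ is a Weil height for a $\Q$-divisor of degree one.

Let $R=\End(J)\otimes\R$. The Rosati involution $\alpha\mapsto\alpha^\dagger$ is the adjoint for $\langle\,,\rangle$. Let $\tr(\alpha)$ be half the trace of $\alpha$ on $H_1(J(\mathbb C),\R)$. Then
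\[
(\alpha,\gamma)=\tr(\alpha^\dagger\gamma)
\]
is a Euclidean inner product on $R$, and $\|1\|^2=g$.

\subsection{Divisors on $X\times X$}
For $\alpha\in\End(J)$, the symmetric line bundle
\[
\cP_\alpha=(p_1+\alpha p_2)^*\Theta\otimes p_1^*\Theta^{-1}\otimes(\alpha p_2)^*\Theta^{-1}
\]
on $J\times J$ has canonical height $\langle P,\alpha Q\rangle$. Let $T_\alpha$ be the class of its pullback to $X\times X$, and let $F_i$ be the class of a fibre of the $i$th projection. By the theory of correspondences \cite[\S11.5]{BL}, the map $\alpha\mapsto T_\alpha$ identifies $\End(J)$ with the orthogonal complement of $\Z F_1\oplus\Z F_2$ in $\NS(X\times X)$, and
\[
T_\alpha\cdot T_\gamma=-2(\alpha,\gamma).
\]
The diagonal has class $F_1+F_2-T_1$.

Let $C\subset X\times X$ be an irreducible curve which is not a fibre. We call $m_i=C\cdot F_i\geq1$ its \emph{degrees}, and we define $\gamma_C\in\End(J)$ by
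\[
C\equiv m_2F_1+m_1F_2-T_{\gamma_C}.
\]

\begin{Lemma}\label{lem:adj}
We have $\|\gamma_C\|^2\leq m_1m_2+(g-1)\min(m_1,m_2)$.
\end{Lemma}
\begin{proof}
By adjunction, and the Riemann--Hurwitz formula for the normalisation of $C$,
\[
C^2+(2g-2)(m_1+m_2)=2p_a(C)-2\geq(2g-2)\max(m_1,m_2).
\]
Now substitute $C^2=2m_1m_2-2\|\gamma_C\|^2$.
\end{proof}

For scalar $\alpha$, a criterion of the following kind goes back to Vojta \cite{vojta89}.

\begin{Lemma}\label{lem:nef}
Let $d_1,d_2>0$. If $d_1d_2-\|\alpha\|^2\geq(g-1)d_2^2$, then $L=d_1F_1+d_2F_2-T_\alpha$ is nef.
\end{Lemma}
\begin{proof}
The degree of $L$ on a fibre is positive. For any other irreducible curve $C$, Lemma \ref{lem:adj} gives
\[
2(\alpha,\gamma_C)\leq2\|\alpha\|\sqrt{m_1(m_2+g-1)}\leq\frac{\|\alpha\|^2}{d_2}m_1+d_2(m_2+g-1).
\]
Hence
\[
L\cdot C=d_1m_1+d_2m_2-2(\alpha,\gamma_C)\geq\Bigl(d_1-\frac{\|\alpha\|^2}{d_2}\Bigr)m_1-(g-1)d_2\geq0.\qedhere
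\]
\end{proof}

\subsection{The endomorphism attached to a pair of points}

\begin{Definition}
For $x,y\in X(\Qb)$ of positive height, let $\beta(x,y)$ be the element of $R$ such that
\[
(\alpha,\beta(x,y))=\frac{\langle\iota x,\alpha\,\iota y\rangle}{2\sqrt{h(x)h(y)}}\qquad\text{for all }\alpha\in R.
\]
\end{Definition}

We have $\beta(y,x)=\beta(x,y)^\dagger$, so $\|\beta(x,y)\|$ is symmetric in $x$ and $y$.

\begin{Lemma}\label{lem:limit}
Let $C$ be as above and let $\epsilon>0$ be rational. There is a constant $c$, effective in terms of $C$ and $\epsilon$, such that all $(x,y)\in C(\Qb)$ with $h(x),h(y)>c$ satisfy
\[
\Bigl\|\beta(x,y)-\frac{\gamma_C}{\sqrt{m_1m_2}}\Bigr\|\leq\epsilon.
\]
In particular $\|\beta(x,y)\|\leq\bigl(1+(g-1)/\max(m_1,m_2)\bigr)^{1/2}+\epsilon$.
\end{Lemma}
\begin{proof}
Let $C'$ be the normalisation of $C$, of genus $g'$. Let $h_0\geq0$ be a Weil height for a point $P_0$ of $C'$. If $D$ is a divisor on $C'$ and $N\geq1$, the two divisors
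\[
2g'P_0\pm N\bigl(D-(\deg D)P_0\bigr)
\]
are base point free, so their heights are effectively bounded below. It follows that $h_D/h_0$ tends to $\deg D$ as $h_0\to\infty$, at an effective rate.

Apply this to $h(x)$, $h(y)$ and $\langle\iota x,\alpha\iota y\rangle$, with $\alpha$ running over a basis of $\End(J)$. The corresponding degrees are $m_1$, $m_2$ and $T_\alpha\cdot C=2(\alpha,\gamma_C)$. This proves the first assertion, and the second follows from Lemma \ref{lem:adj}.
\end{proof}

\section{Near-orthogonality of large points}\label{sec:orth}

For an integer $k\geq2$ put $\lambda_k=1+(g-1)/k$. The aim of this section is the following result, which involves no field of definition and no rank.

\begin{Theorem}\label{thm:orth}
Let $k\geq2$ and let $\epsilon>0$ be rational. There are an effective constant $c>0$ and an effective symmetric curve $Z\subset X\times X$ containing the diagonal, all of whose components have degrees $1\leq m_1,m_2<k$, such that the following hold whenever $h(x),h(y)>c$.
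\begin{enumerate}
\item[(i)] $\|\beta(x,x)-1\|\leq\epsilon$.
\item[(ii)] If $(x,y)\notin Z$, then $\|\beta(x,y)\|\leq\sqrt{\lambda_k}+\epsilon$.
\end{enumerate}
\end{Theorem}

\subsection{R\'emond's inequality}
Let $\cL$ be a very ample line bundle on $X$, let $W$ be a basis of its sections, and let $h_W$ be the associated Weil height. For a pair $a=(a_1,a_2)$ of positive integers put
\[
\cN_a=\cL^{a_1}\boxtimes\cL^{a_2},\qquad h_a(x,y)=a_1h_W(x)+a_2h_W(y).
\]
We use the following special case of \cite[Th\'eor\`eme 1.2]{remond}. In it there are two factors, no blowing up is performed, and the auxiliary very ample bundle is $\cN_a^{t_1}$ with its monomial coordinates.

\begin{Theorem}[R\'emond]\label{thm:remond}
Given positive integers $t_1,t_2,M,\delta$, there are explicit constants $c_1,c_2,c_3>0$, depending only on these integers and on $(X,W)$, with the following property. Let $z=(x,y)\in X(\Qb)^2$, and let $\cM$ be a nef line bundle on $X\times X$ such that
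\begin{enumerate}
\item[(a)] $\cM\cdot\cM\geq a_1a_2$, $\ \cM\cdot F_2\geq a_1$ and $\cM\cdot F_1\geq a_2$;
\item[(b)] $\cN_a^{t_1}\otimes\cM^{-1}$ is generated by a family $\Sigma$ of $M$ sections;
\item[(c)] there is an injection $\cN_a^{t_1}\otimes\cM^{-1}\to\cN_a^{t_2}$, an isomorphism near $z$, which takes $\Sigma$ to a family of polynomials of bidegree $t_2a$ in the coordinates $W$, whose coefficients have joint height at most $\delta(a_1+a_2)$.
\end{enumerate}
If $a_1/a_2\geq c_2$ and $h_W(x),h_W(y)\geq c_3$, then
\[
t_1h_a(z)-h_{\mathrm{Weil}}(\Sigma(z))\geq h_a(z)/c_1.
\]
\end{Theorem}

\subsection{Heights for a class of positive square}
Call a triple $\tau=(d_1,d_2,\alpha)$ \emph{admissible} if $d_1,d_2$ are positive multiples of $4g$, $\alpha\in\End(J)$, and $d_1d_2>\|\alpha\|^2$. For $q$ a power of $2$, put
\[
\Phi_{\tau,q}(x,y)=q^2d_1h(x)+d_2h(y)-q\langle\iota x,\alpha\,\iota y\rangle.
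\]

\begin{Proposition}\label{prop:lower}
For each admissible $\tau$ there are an effective constant $c_\tau$ and an effective proper closed subset $Y_\tau\subset X\times X$ such that
\[
\Phi_{\tau,q}(x,y)\geq-c_\tau q^2
\]
for all $q=2^j\geq1$ and all $(x,y)\notin Y_\tau$ with $h(x),h(y)>c_\tau$.
\end{Proposition}
\begin{proof}
All implied constants below are effective and independent of $q,x,y$.

The bundle $\cH=\Theta^4$ defines a projectively normal embedding of $J$. Take $\cL=\iota^*\cH$, which has degree $4g$. On $J\times J$ define
\[
\cN_0=\cH\boxtimes\cH,\qquad\cM_0=\bigl(\cH^{d_1/4g}\boxtimes\cH^{d_2/4g}\bigr)\otimes\cP_\alpha^{-1}.
\]
Let $\phi_q(x,y)=(q\,\iota x,\iota y)$ and $a=(q^2,1)$, so that $\phi_q^*\cN_0\simeq\cN_a$. The bundle $\cM=\phi_q^*\cM_0$ has class
\[
q^2d_1F_1+d_2F_2-T_{q\alpha},
\]
and $\Phi_{\tau,q}=\hat h_{\cM_0}\circ\phi_q$.

We first treat large $q$, by checking the hypotheses of Theorem \ref{thm:remond}. By Lemma \ref{lem:nef}, $\cM$ is nef as soon as $q^2(d_1d_2-\|\alpha\|^2)\geq(g-1)d_2^2$. Condition (a) holds because $\cM\cdot\cM$ is $q^2$ times the positive integer $2(d_1d_2-\|\alpha\|^2)$, while $\cM\cdot F_2=q^2d_1$ and $\cM\cdot F_1=d_2$.

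Choose $t\geq1$ such that $\cN_0^t\otimes\cM_0^{-1}$ and $\cN_0^t\otimes\cM_0$ are globally generated, by sections $u_1,\dots,u_M$ and $v_1,\dots,v_{M'}$ respectively. Set $t_1=t$, $t_2=2t$ and $\Sigma=(\phi_q^*u_i)_i$. Then (b) holds.

By projective normality, each $u_iv_{i'}$ is a fixed polynomial of bidegree $(2t,2t)$ in the coordinates of $J\times J$. Likewise the isomorphism $[2]^*\cH\simeq\cH^4$ expresses duplication on all of $J$ by a fixed system of quartic forms. Let $H_j$ be the height of the $j$th iterate of this system, using the sum of the absolute values of the coefficients at archimedean places. Then $H_{j+1}\leq4H_j+H_1$. Thus $[q]$ is given by forms of degree $q^2$ and height $O(q^2)$. The coordinates of $J$ restrict to linear forms in $W$, so the sections $\phi_q^*(u_iv_{i'})$ are polynomials in $W$ of bidegree $2ta$ and joint height $O(q^2)$. Given $z$, choose $i'$ with $v_{i'}(\phi_q(z))\neq0$. Multiplication by $\phi_q^*v_{i'}$ is then an injection as in (c), with $\delta$ independent of $q$ and $z$.

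Finally, we have
\begin{align*}
h_a(z)&=\hat h_{\cN_0}(\phi_q(z))+O(q^2),\\
h_{\mathrm{Weil}}(\Sigma(z))&=t\,\hat h_{\cN_0}(\phi_q(z))-\Phi_{\tau,q}(z)+O(1).
\end{align*}
Since $h_a\geq0$, Theorem \ref{thm:remond} gives $\Phi_{\tau,q}(z)\geq-O(q^2)$, provided that $q$, $h(x)$ and $h(y)$ exceed effective constants.

Finitely many $q$ remain. For each of them $\cM$ has positive square and positive degree on $F_1+F_2$. By Riemann--Roch some power of $\cM$ has a nonzero section, which can be found by search. Outside the divisor of this section, the height $\Phi_{\tau,q}$ is effectively bounded below. We take $Y_\tau$ to be the union of the supports of these divisors.
\end{proof}

\subsection{Proof of Theorem \ref{thm:orth}}
We claim that there is an effective finite set $\mathcal T$ of admissible triples such that, for every $w\in[1,2]$ and every $\beta\in R$ with $\|\beta\|\geq1+\epsilon$, some $(d_1,d_2,\alpha)\in\mathcal T$ satisfies
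\begin{equation}\label{eq:net}
d_1/w+d_2w-2(\alpha,\beta)<-1.
\end{equation}
It suffices to treat $\|\beta\|=1+\epsilon$. Indeed \eqref{eq:net} forces $(\alpha,\beta)>0$, so it persists when $\beta$ is scaled up.

Given such a pair $(w,\beta)$, consider the real triple $(w,\,1/w,\,(1+\epsilon)^{-3/2}\beta)$. It satisfies $d_1d_2>\|\alpha\|^2$, and the left side of \eqref{eq:net} equals $2-2\sqrt{1+\epsilon}<0$. Both inequalities are open and homogeneous. Hence a suitable multiple of a nearby rational triple is admissible and satisfies \eqref{eq:net} on a neighbourhood of $(w,\beta)$. Compactness gives $\mathcal T$. It can be found by search, since whether a given finite set has the required property is a decidable question about polynomial inequalities over $\R$.

Let $Y$ be the union of the $Y_\tau$ for $\tau\in\mathcal T$, their transposes, and the diagonal. Let $c$ be positive and at least as large as every $c_\tau$. Suppose that
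\[
h(y)\geq h(x)>c\qquad\text{and}\qquad\|\beta(x,y)\|\geq1+\epsilon.
\]
Write $\sqrt{h(y)/h(x)}=qw$ with $q=2^j\geq1$ and $w\in[1,2]$, and choose $\tau$ satisfying \eqref{eq:net} for $(w,\beta(x,y))$. Then
\[
\Phi_{\tau,q}(x,y)=q\sqrt{h(x)h(y)}\,\Bigl(\frac{d_1}{w}+d_2w-2(\alpha,\beta(x,y))\Bigr)<-q^2h(x)<-c_\tau q^2.
\]
Proposition \ref{prop:lower} forces $(x,y)\in Y$. By symmetry, the same conclusion holds if $h(x)\geq h(y)>c$.

Increase $c$ so that no pair with both heights greater than $c$ lies on a fibre contained in $Y$. Let $Z$ be the union of the remaining components of $Y$ for which $\max(m_1,m_2)<k$. On each of the other components, Lemma \ref{lem:limit} gives $\|\beta(x,y)\|\leq\sqrt{\lambda_k}+\epsilon$ after a further effective increase of $c$. This proves (ii). Part (i) is Lemma \ref{lem:limit} for the diagonal. \qed

\begin{Remark}
The limit $1$ of the constants $\lambda_k$ cannot be lowered in general. Suppose that $\pi:X\to E$ is a nonconstant map to an elliptic curve. The components of a general fibre of $(x,y)\mapsto\pi(x)-\pi(y)$ have self-intersection zero, so $\|\beta\|$ tends to $1$ along each of them by Lemma \ref{lem:limit}.
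\end{Remark}

\section{The rank condition}\label{sec:rank}

We now fix a model of $X$ over a number field $K$.

\subsection{A trace inequality}
The following is a version, for modules over $\End_K(J)$, of Welch's bound \cite{welch} for systems of nearly orthogonal vectors.

\begin{Proposition}\label{prop:trace}
Let $0<\epsilon<1$. Let $\Omega\subset X(K)$ consist of $n\geq1$ points of positive height, each satisfying $\|\beta(x,x)-1\|\leq\epsilon$. Then all $r_j$ are positive, and
\[
(1-\epsilon)^2n^2\,\sigma(X/K)\leq\sum_{x,y\in\Omega}\|\beta(x,y)\|^2.
\]
\end{Proposition}
\begin{proof}
Write $\End_K(J)\otimes\Q=\prod_jD_j$, where $D_j=\End_K(B_j)\otimes\Q$ is simple with identity $1_j$. The Rosati involution preserves $\End_K(J)$, and by positivity it preserves each $D_j$. Hence the subspaces $R_j=D_j\otimes\R$ of $R$ are mutually orthogonal. Let $\beta_j(x,y)$ be the orthogonal projection of $\beta(x,y)$ to $R_j$.

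All finite-dimensional $D_j$-modules have traces over $\Q$ proportional to the reduced trace. Since $\dim_\Q D_j=e_j$ and $\tr(1_j)=g_j$, right multiplication by $\gamma\in R_j$ on $R_j$ has trace $(e_j/g_j)\tr(\gamma)$.

The Euclidean space $V_j=1_j(J(K)\otimes\R)$ has dimension $r_j$. For $x\in\Omega$ define
\[
U_x:R_j\to V_j,\qquad\alpha\mapsto\alpha\,\iota(x)/\sqrt{2h(x)}.
\]
For $\alpha,\alpha'\in R_j$ we have
\[
\langle U_x\alpha,U_y\alpha'\rangle=(\alpha^\dagger\alpha',\beta_j(x,y))=(\alpha',\alpha\beta_j(x,y)).
\]
Thus $U_y^*U_x$ is right multiplication by $\beta_j(x,y)$, and $U_x^*U_y$ is right multiplication by $\beta_j(x,y)^\dagger$.

Consider the self-adjoint operator $S=\sum_{x\in\Omega}U_xU_x^*$ on $V_j$. Using
\[
\tr\beta_j(x,x)=(1_j,\beta(x,x))\geq g_j-\epsilon\sqrt{g_j}\geq(1-\epsilon)g_j,
\]
we find
\[
\Tr(S)\geq(1-\epsilon)ne_j,\qquad\Tr(S^2)=\frac{e_j}{g_j}\sum_{x,y\in\Omega}\|\beta_j(x,y)\|^2.
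\]
The first inequality shows that $r_j>0$. The Cauchy--Schwarz inequality $\Tr(S)^2\leq r_j\Tr(S^2)$ now gives
\[
(1-\epsilon)^2n^2\,\frac{g_je_j}{r_j}\leq\sum_{x,y\in\Omega}\|\beta_j(x,y)\|^2.
\]
Sum over $j$ and use $\sum_j\|\beta_j\|^2\leq\|\beta\|^2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $k\geq2$ satisfy $\lambda_k<s$, and let $n$ be the least integer greater than $(g-\lambda_k)/(s-\lambda_k)$. Then $n\geq1$ and $ns>g+(n-1)\lambda_k$. Choose a rational $\epsilon\in(0,1)$ so small that
\begin{equation}\label{eq:eps}
(1-\epsilon)^2ns>(\sqrt g+\epsilon)^2+(n-1)(\sqrt{\lambda_k}+\epsilon)^2.
\end{equation}
Take $c$ and $Z$ from Theorem \ref{thm:orth}. They depend only on $X_{\Qb}$, $s$ and $k$.

Suppose that $\sigma(X/K)\geq s$ and that $X(K)$ contains $n$ points of height greater than $c$, no two of which form a pair on $Z$. Proposition \ref{prop:trace} and Theorem \ref{thm:orth} give
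\[
(1-\epsilon)^2n^2s\leq n(\sqrt g+\epsilon)^2+n(n-1)(\sqrt{\lambda_k}+\epsilon)^2,
\]
contrary to \eqref{eq:eps}. A maximal set of such points $x_i$ therefore has at most $(g-\lambda_k)/(s-\lambda_k)$ elements. By maximality, every point of $X(K)$ of height greater than $c$ lies in some $Z(x_i)$.

As $k\to\infty$ this bound tends to $(g-1)/(s-1)$. We may thus choose $k$, in terms of $g$ and $s$, so that its integer part is at most $(g-1)/(s-1)$. This proves (i).

For (ii) take $k=2$. Then $\lambda_2=(g+1)/2$, and the bound is $(g-1)/(2s-g-1)$. Every component of $Z$ now has degrees $(1,1)$, and so is the graph of an automorphism. Finally, take the larger of the two constants $c$. \qed

\subsection{Comparison with quadratic Chabauty}

\begin{Lemma}\label{lem:sigma}
Condition \eqref{eq:qc} implies $\sigma(X/K)>1$. If $J$ is isogenous to a product of abelian varieties of $\mathrm{GL}_2$-type, then $\sigma(X/K)\geq g^2/r$.
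\end{Lemma}
\begin{proof}
Put $\rho_j=\rho(B_j)$, so that $1\leq\rho_j\leq e_j$ and $\rho(J)=\sum\rho_j$. Suppose that $\sigma\leq1$. If $l=1$, then $r\geq ge_1\geq g\rho(J)\geq g+\rho(J)-1$. If $l>1$, every term of $\sigma$ is less than $1$, so
\[
r_j\geq g_je_j+1\geq g_j+\rho_j,
\]
and $r\geq g+\rho(J)$. In both cases \eqref{eq:qc} fails.

For the second assertion, note that $\End_K(J)\otimes\Q$ contains a commutative semisimple subalgebra over which $H_1(J(\mathbb C),\Q)$ is free of rank $2$. If $A$ is of $\mathrm{GL}_2$-type, its field $F$ acts unitally on each isotypic factor of $A$, and so embeds in the endomorphism algebra of that factor. As $[F:\Q]=\dim A$, each such factor has endomorphism rank at least its dimension. Each $B_j$ is isogenous to a product of such factors, so $e_j\geq g_j$. By Cauchy--Schwarz,
\[
\sigma\geq\sum_j g_j^2/r_j\geq g^2/r.\qedhere
\]
\end{proof}

Corollary \ref{cor:gl2} follows from Theorem \ref{thm:main}(ii) with $s=g$.

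\section{Twists and bielliptic curves}\label{sec:twists}

\subsection{Twists of a fixed curve}
Call a point \emph{free} if its stabiliser in $G=\Aut(X_{\Qb})$ is trivial.

\begin{Corollary}\label{cor:twists}
Fix $X/K$ and a rational $s>1$, and let $Z$ be as in Theorem \ref{thm:main}. There is a finite set of twists of $X$, effective in terms of $X/K$ and $s$, such that every other twist $X'$ with $\sigma(X'/K)\geq s$ has the following properties. The free points of $X'(K)$ lie in at most $(g-1)/(s-1)$ sets $Z(x)$. If $s>(g+1)/2$, they lie in at most $(g-1)/(2s-g-1)$ orbits of $G$.
\end{Corollary}
\begin{proof}
Choose an isomorphism $X'_{\Qb}\simeq X_{\Qb}$. A point of $X'(K)$ becomes a point $x\in X(\Qb)$ whose Galois conjugates lie in $Gx$, so $x$ has degree at most $\#G$ over $K$. If $x$ is free, the Galois action on $x$ determines the cocycle defining $X'$. By Northcott's theorem, only an effective finite set of twists has a free rational point of height at most $c$. Apply Theorem \ref{thm:main} to the others.
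\end{proof}

\subsection{Proof of Theorem \ref{thm:biell}}
The Jacobian of $X^d$ is isogenous to $E_1^d\times E_2^d$. In case (i), Lemma \ref{lem:sigma} gives $\sigma(X^d/K)\geq2$. In case (ii) there is one isotypic factor, with $g_1=2$, $e_1\geq4$ and $r_1\leq4$, so again $\sigma(X^d/K)\geq2$. By Theorem \ref{thm:main}(ii) with $g=s=2$, the points of $X^d(K)$ of height greater than $c$ lie in at most one orbit.

A non-Weierstrass point of $X^d(K)$ corresponds to a point of $X$ whose field of definition is exactly $K(\sqrt d)$. By Northcott's theorem, such points of height at most $c$ occur only for an effective finite set of classes $d$. \qed

\subsection{Examples}
The curve $y^2=x^6-2x^4-x^2+1$ over $\Q$ and the curve $X_0(37)$ over $\Q(i)$, both treated in \cite{BD1}, have two elliptic quotients of rank one. Corollary \ref{cor:gl2} applies to them. The same height bound holds over every number field in which those two ranks remain equal to one.

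For a bielliptic curve of genus two whose quotients have ranks $1$ and $t\geq1$, we have $\sigma\geq1+1/t$. Theorem \ref{thm:main}(i) then leaves at most $t$ exceptional classes, whatever the value of $t$.

The curves $y^2=x^6+ax^4+ax^2+1$, studied in \cite{BD2}, have Jacobian isogenous to $E^2$ for an elliptic curve $E$. Thus $\sigma\geq4/\rk E(K)$. In rank at most one there are no exceptions, as in Theorem \ref{thm:MD}. In rank two there is at most one exceptional orbit. In rank three, where $J(K)$ has rank six, there are at most three exceptional classes.

\end{document}
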